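\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Failure of continuous approximation]{Failure of continuous approximation in semi-positive and big classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
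Let $\theta$ be a smooth form in a big class $\a$ on a compact K\"ahler manifold of dimension $n$. We study whether $\theta$-plurisubharmonic functions are decreasing limits of exponentially continuous ones with minimal singularities. We prove that they are, without any further hypothesis, when $n\le 2$. For every $n\ge5$ we show that they need not be, even if $\theta$ is semi-positive. It follows that the Monge-Amp\`ere equation in a semi-positive and big class can have a discontinuous solution for a smooth positive volume form. We also construct a nef and big class with bounded but no continuous potentials, and one whose polar locus is not closed.
\end{abstract}


\maketitle

\section{Introduction}

Consider a compact connected K\"ahler manifold $X$ of dimension $n$ and a smooth closed real $(1,1)$-form $\theta$ whose class $\a\in H^{1,1}(X,\R)$ is big. We write $PSH(X,\theta)$ for the set of quasi-plurisubharmonic functions $\f$ with $\theta+dd^c\f\ge0$, where $dd^c=\frac{i}{\pi}\partial\overline\partial$. For a continuous function $h$, the envelope
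$$
P_\theta(h):=\sup\{u\in PSH(X,\theta)\,|\,u\le h\}
$$
is $\theta$-psh and has {\it minimal singularities}: it dominates every $\theta$-psh function up to a constant. The {\it polar locus} $P(\a)$ is the set where $V_\theta:=P_\theta(0)$ equals $-\infty$, and the {\it non-bounded locus} $NB(\a)$ is the closed set of points near which $V_\theta$ is unbounded.

A function $\f$ is {\it exponentially continuous} if $e^\f$ is continuous. Let us say that $\a$ has the {\it approximation property} if each $\theta$-psh function is the decreasing limit of a sequence of exponentially continuous $\theta$-psh functions with minimal singularities. This does not depend on the choice of $\theta$, and it forces $P(\a)=NB(\a)$.

The main theorem of Eyssidieux, Guedj and Zeriahi in \cite{EGZ15} asserts the converse. Its proof uses the argument for the viscosity comparison principle of \cite{EGZ11}, in which Streets later found a gap. The erratum \cite{EGZ17} restores that principle on the ample locus $\Amp(\a)$, and records continuity at the boundary of $\Amp(\a)$ as an open question. In this note we show that the hypothesis $P(\a)=NB(\a)$ can be dropped on surfaces, and that from dimension five on it is neither sufficient nor automatic.

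\medskip
\noindent{\bf THEOREM.}
{\it If $n\le2$, every big class has the approximation property.

For every $n\ge5$, each of the following occurs for some projective manifold $X$ of dimension $n$ and the first Chern class $\a$ of a nef and big line bundle.
\begin{enumerate}[\rm(A)]
\item The class $\a$ contains a smooth semi-positive form $\theta$, and some bounded $\theta$-psh function is not a decreasing limit of continuous $\theta$-psh functions.
\item The class $\a$ contains a positive current with bounded potentials, but no positive current with continuous potentials.
\item The set $P(\a)$ is not closed. In particular $P(\a)\neq NB(\a)$.
\end{enumerate}}
\medskip

In (A) and (B) we have $P(\a)=NB(\a)=\emptyset$. The main theorem of \cite{EGZ15} is thus false as stated, and by (A) it cannot be repaired by assuming that one continuous, or even smooth, potential exists. Part (A) also gives a negative answer to the question of smooth approximation in semi-positive and big classes from \cite{DGZ}. Part (C) settles the problem, raised in \cite{EGZ15} and \cite{DGZ}, of whether the two loci can differ.

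\smallskip

The examples combine two constructions:

-- a way of turning finitely many linear identifications between vector spaces into a nef and big line bundle, whose psh metrics must respect these identifications;

-- an explicit psh function on a domain of $\C^2$, with infinitely many narrow wells, which does not increase along the moves $(t,c)\mapsto(t,c-t)$ and $(2t,0)\mapsto(t,1)$.

\smallskip

They have the following consequence for the question left open in \cite{EGZ17}.

\medskip
\noindent{\bf COROLLARY.}
{\it For every $n\ge5$ there are a projective manifold $X$ of dimension $n$, a smooth closed form $\theta\ge0$ and a smooth positive volume form $dV$, with $\int_X\theta^n=\int_XdV$, such that the bounded $\theta$-psh solutions of $(\theta+dd^c\f)^n=dV$ are discontinuous.}
\medskip

A fortiori these solutions are not H\"older continuous, which answers the question in \cite[\S3.2]{DGZ} in the generality in which it is posed.

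Let us compare with the known positive results. Solutions are locally H\"older continuous on $\Amp(\a)$ \cite{DDG}. When $\theta$ is the pull-back, to a resolution, of a K\"ahler form on a compact normal space, global continuity and approximation both hold. This is due to Cho and Choi \cite{CC}; earlier work includes \cite{CGZ} for Hodge forms and \cite{GGZ} for continuity at isolated singularities. The corollary on normal K\"ahler spaces in \cite{EGZ15} is therefore correct, while (A) shows that the theorem of Cho and Choi does not extend to arbitrary semi-positive and big forms. Concerning (C), Lesieutre \cite{Les} found big classes whose non-nef locus is not Zariski closed. In our example the non-nef locus is empty.

\medskip

\noindent{\it Plan of the note.} Section \ref{sec:surfaces} shows that the continuity of an envelope can be tested on $X\setminus\Amp(\a)$, which settles the case of surfaces. Section \ref{sec:diagrams} reduces the construction of examples to statements about psh functions on vector spaces. We prove (A), (B) and the Corollary in section \ref{sec:semipositive}, and (C) in section \ref{sec:polar}.

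\section{The case of surfaces}\label{sec:surfaces}

In this section $\a=\{\theta\}$ is a big class and $\Sigma:=X\setminus\Amp(\a)$. By \cite[Theorem 3.17]{Bou} there are a K\"ahler form $\omega$ and a function $\p_0$ with analytic singularities exactly along $\Sigma$, such that $\theta+dd^c\p_0\ge\omega$.

\subsection{Continuity along the non-ample locus}

We use suprema over coordinate balls as in \cite{BK}, and the Kiselman-Legendre transform as in \cite{BD,DDG}.

\begin{thm}\label{thm:restriction}
Let $h$ be continuous and $u=P_\theta(h)$. If the restriction of $e^u$ to $\Sigma$ is continuous, then $e^u$ is continuous on $X$.
\end{thm}

\begin{proof}
Since $u$ is upper semi-continuous, it suffices to prove lower semi-continuity at a point $x_0$ with $u(x_0)>-\infty$. Adding constants, we assume $u(x_0)=0$ and $\p_0\le h$.

Choose finitely many coordinate balls $U'_a\Subset U_a\Subset U''_a$ such that the $U'_a$ cover $X$, and smooth potentials $g_a$ of $\theta$ on $U''_a$. For $x$ near $\overline{U}_a$ and small $r>0$, set
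$$
M_a(x,r)=\sup_{\overline B_a(x,r)}(u+g_a)-g_a(x)+C_1r,
$$
where $\overline B_a$ denotes a closed coordinate ball. This is convex and non-decreasing in $\log r$. There is $C_0\ge2$ such that $\overline B_a(x,r/C_0)\subset\overline B_b(x,r)$ on overlaps. The $g_a$ being Lipschitz, we can fix $C_1$ so that
\begin{equation}\label{eq:charts}
M_a(x,r/C_0)\le M_b(x,r).
\end{equation}
Fix also $A>0$ and smooth functions $\chi_a\le0$, with $\chi_a=0$ on $U'_a$, $\chi_a\le-\log C_0$ near $\partial U_a$, and $dd^c\chi_a\ge-A\omega$.

Let $\e>0$. Choose $r_1$ so small that $M_a(\cdot,r_1)\le h+\e$ on $U_a$ for all $a$, and $M_a(\cdot,r_1)\le\e$ near $x_0$ whenever $x_0\in U_a$. For $\delta>0$ the function
$$
T_a(x)=\inf_{0<r<r_1}\big\{M_a(x,r)+\delta\log(r_1/r)\big\}
$$
is $\theta$-psh by Kiselman's minimum principle \cite{Kis}. By \eqref{eq:charts} we have $T_a\le T_b+\delta\log C_0$ on overlaps. Hence
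$T(x):=\max_{U_a\ni x}(T_a+\delta\chi_a)(x)$ is $(\theta+A\delta\omega)$-psh on $X$, and $T\le h+\e$. The definition of $u$ now gives
\begin{equation}\label{eq:lower}
u\ge\frac{T-\e+A\delta\p_0}{1+A\delta}\qquad\text{for every }\delta>0.
\end{equation}

Work in a chart with $x_0\in U'_a$ and put $S=\Sigma\cup\{x_0\}$. The restriction of $u$ to $S$ is continuous at $x_0$. Let $x\notin S$ be close to $x_0$ and $d=\dist(x,S)$. Then $M_a(x,2d)\ge-\e$, and $\p_0(x)\ge N\log d-C$ by the \L ojasiewicz inequality, where $N$ and $C$ do not depend on $x$ or $\e$. Take
$$
\delta=\frac{2\e}{\log(r_1/2d)}.
$$
By convexity, the slope of $M_a(x,r)$ with respect to $\log r$ is at most $\delta$ for $r\le2d$. Therefore $T(x)\ge T_a(x)\ge-\e$. Letting $x\to x_0$ in \eqref{eq:lower}, we obtain $\liminf u(x)\ge-2(1+AN)\e$, and $\e$ is arbitrary.
\end{proof}

\subsection{Approximation on surfaces}

\begin{thm}\label{thm:surfaces}
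A big class $\a$ has the approximation property if $n\le2$, or if $\a$ is nef and $\dim\Sigma\le1$.
\end{thm}

\begin{proof}
Suppose first that $\a$ is nef and $\dim\Sigma\le1$. By \cite{CT}, $\Sigma$ is the union of the positive-dimensional subvarieties $S$ with $\int_S\a^{\dim S}=0$. It is thus a finite union of curves on which $\a$ has degree zero. On the normalization of such a curve, a $\theta$-psh function $u$ is either identically $-\infty$, or satisfies $\theta+dd^cu=0$ and is smooth. So $e^u|_\Sigma$ is always continuous, and by Theorem \ref{thm:restriction} all envelopes $P_\theta(h)$ are exponentially continuous. Given $\f\in PSH(X,\theta)$, take continuous functions $h_j$ decreasing to $\f$. Since $\f\le P_\theta(h_j)\le h_j$, the envelopes $P_\theta(h_j)$ decrease to $\f$.

A big class on a curve is K\"ahler. On a surface we use the Zariski decomposition $\a=\a'+\{D\}$ \cite{Bou}: the class $\a'$ is nef and big, $D=\sum a_jD_j$ is an effective real divisor, and every positive current in $\a$ dominates $[D]$. If $s_j$ is the canonical section of $\cO(D_j)$, measured in a smooth metric, then
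$PSH(X,\theta)=\sum a_j\log|s_j|+PSH(X,\theta')$ for a smooth form $\theta'\in\a'$. The first case applies to $\a'$.
\end{proof}

\section{From linear diagrams to nef and big classes}\label{sec:diagrams}

It is well known that gluing varieties along subvarieties can generate equivalence relations with infinite classes (see \cite{Kol}). We realize such relations by chains of rational curves of degree zero in a smooth variety, and we extend psh metrics to that variety.

\subsection{Diagrams and weights}

\begin{defi}
A linear diagram $\cD$ consists of finitely many non-zero hermitian vector spaces $E_v$, $v\in V$, and finitely many links. A link is a pair of injective linear maps $a:F\to E_v$, $b:F\to E_{v'}$, where $F\neq0$ and $v=v'$ is allowed. We then write $a\mu\sim b\mu$ and $b\mu\sim a\mu$ for $\mu\in F\setminus\{0\}$.

A weight on $\cD$ is a function $\Phi$ on the disjoint union of the $E_v\setminus\{0\}$, which is psh or identically $-\infty$ on each of them, and satisfies
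$$
\Phi(z\xi)=\Phi(\xi)+\log|z|\quad(z\in\C^*),\qquad
\Phi(\xi)=\Phi(\xi')\quad\text{if }\xi\sim\xi'.
$$
\end{defi}

We call the first of these identities log-homogeneity. The symbol $\sim$ always refers to a single link; we do not take its transitive closure.

\begin{rem}\label{rem:rotation}
Links can impose inequalities. Fix $\lambda\in\C$ of modulus one which is not a root of unity. If $G$ is subharmonic on $\C$ (or identically $-\infty$) and $G(\lambda\zeta)=G(\zeta)$, then $G$ is radial by upper semi-continuity. Hence $G$ is non-decreasing in $|\zeta|$, and $G\equiv-\infty$ as soon as $G(\zeta)=-\infty$ for one $\zeta\neq0$.
\end{rem}

The weights that we are able to extend are the following.

\begin{defi}
A tame family on $\cD$ is a family of real-valued log-homogeneous functions $\Phi(\cdot,\ell)$, indexed by $\ell<\ell_0\le0$, such that
\begin{enumerate}[\rm(T1)]
\item $\Phi(\xi,\ell)$ is non-decreasing in $\ell$, and $(\xi,\tau)\mapsto\Phi(\xi,\re\tau)$ is psh;
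\item $\Phi(\cdot,\ell)$ is $Ce^{-16\ell}$-Lipschitz on the unit sphere of each $E_v$, with $C$ independent of $\ell$;
\item $\Phi(\xi,16\ell)\le\Phi(\xi',\ell)$ whenever $\xi\sim\xi'$.
\end{enumerate}
The decreasing limit $\Phi(\cdot,-\infty)$ is then a weight, which we call tame.
\end{defi}

\begin{thm}\label{thm:real}
Let $\cD$ be a linear diagram and $n>\max_v\dim E_v$. There exist a projective manifold $X$ of dimension $n$, a nef and big line bundle $L$, a smooth form $\theta\in c_1(L)$, and disjoint compact sets $X_v\subset X$ with continuous surjections $\pi:X_v\to\PP(E_v)$, such that:
\begin{enumerate}[\rm(i)]
\item For $\f\in PSH(X,\theta)$, the function
$\widehat\f(\xi):=\log\|\xi\|+\max_{\pi^{-1}[\xi]}\f$
is a weight on $\cD$. It is exponentially continuous if $\f$ is.
\item For every tame weight $\Phi$ there is $\f\in PSH(X,\theta)$ which equals $\Phi(\xi)-\log\|\xi\|$ on $\pi^{-1}[\xi]$, for all $\xi$. If $\Phi-\log\|\cdot\|$ is bounded, then $\f$ can be taken bounded.
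\item If $\cD$ has a smooth weight, then $c_1(L)$ contains a smooth semi-positive form.
\end{enumerate}
\end{thm}

Here $\PP$ denotes the space of lines. The proof occupies the rest of this section.

\subsection{Construction of the manifold}

Replace each link $(F,a,b)$ by two new spaces $F',F''$, both copies of $F$, and the three links $a\mu\sim\mu'$, $\mu'\sim\mu''$, $\mu''\sim b\mu$. Weights and tame families extend to the new diagram, by composing with $a$ on $F'$ and with $b$ on $F''$. Weights on the new diagram restrict to weights on the old one. We may thus assume that each link joins two distinct spaces, and that two spaces are joined by at most one link.

Let $(e_v)$ be the standard basis of $\C^V$, and
$$
M=\PP(\C^V)\times\PP\Big(\bigoplus_vE_v\Big),
$$
with homogeneous coordinates $y=(y_v)$ and $\xi=(\xi_v)$. Put
$$
\omega_M=dd^c\log\|\xi\|+dd^c\log\|y\|,\qquad
\theta_M=dd^c\log\|\xi\|-dd^c\log\|y\|.
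$$
Let $Z\subset M$ be the reduced union of the submanifolds $Z_v=\{[e_v]\}\times\PP(E_v)$ and, for each link,
$$
Z_{vv'}=\big\{([y_ve_v+y_{v'}e_{v'}],[y_v\,a\mu+y_{v'}\,b\mu])\big\}\simeq\PP^1\times\PP(F).
$$
Then $\dim Z<n$. The form $\theta_M$ represents $\cO(-1,1)$, whose restrictions to $Z_v$ and $Z_{vv'}$ are $\cO(1)$ and $\cO(0,1)$; both are nef. We record that at a point of $Z$, represented by unit vectors $(y,\xi)$,
\begin{equation}\label{eq:onZ}
\begin{aligned}
y_v\ne0&\ \Longrightarrow\ C^{-1}\le\|\xi_v/y_v\|\le C,\\
y_vy_{v'}\ne0,\ v\ne v'&\ \Longrightarrow\ \xi_v/y_v\sim\xi_{v'}/y_{v'}.
\end{aligned}
\end{equation}
In the second case $Z$ coincides with $Z_{vv'}$ near the point.

Choose $A=\cO(d,d)$, $d\ge1$, such that $\mathcal I_Z\otimes A$ is generated by sections $s_1,\dots,s_r$, and give $A$ its Fubini-Study metric. By the \L ojasiewicz inequality there is an integer $q\ge3$ with $\dist(\cdot,Z)\le C|s|^{290/q}$ on $M$. Choose sections $\sigma_1,\dots,\sigma_N$ of $A^{q+1}$ without common zero, with $N>n$. In the total space of $(A^{-q})^{\oplus rN}$ the equations
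$$
s_i=\sum_j\sigma_jw'_{ij},\qquad1\le i\le r,
$$
define an affine bundle $Y_0$ over $M$. It is a smooth irreducible quasi-projective variety of dimension at least $n$, which meets the zero section exactly along $Z$.

Embed $Y_0$ in a projective space, and let $Y$ be its intersection with $\dim Y_0-n$ general hypersurfaces of large degree containing $Z$. By Bertini's theorem $Y\setminus Z$ is smooth and irreducible of dimension $n$. There are fewer equations than the codimension of $Z$ in $Y_0$, so their differentials are independent at a general point of each component of $Z$. Thus $Y$ is an irreducible local complete intersection, whose singular locus has dimension at most $\dim Z-1\le n-2$. By Serre's criterion, $Y$ is normal.

Let $\cE$ be the total space of $(A^{-1})^{\oplus rN}$, with fibre coordinates $w=(w_{ij})$ and hermitian norm $|w|$. Consider the inverse image of $Y$ under the finite map $w'_{ij}=w_{ij}^q$, and pick an irreducible component which maps onto $Y$. We let $X$ be a projective desingularization of the closure of this component in $\PP(\cE\oplus\cO)$, and $X^0\subset X$ be the part lying over $\cE$. We obtain a morphism $p:X\to M$ and a proper, surjective, generically finite morphism $\pi:X^0\to Y$, with $\pi^{-1}(Z)=\{w=0\}$. We set $X_v=\pi^{-1}(Z_v)$. On $X^0$,
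\begin{equation}\label{eq:close}
s_i\circ p=\sum_j\sigma_jw_{ij}^q,\qquad\text{hence}\qquad\dist(p(x),Z)\le C|w|^{290}.
\end{equation}
From now on pull-backs are omitted from the notation.

We have $dd^c\log|w|\ge\omega_M\ge-\theta_M$. The form $\beta=\frac12dd^c\log(1+|w|^2)$ extends smoothly to $\PP(\cE\oplus\cO)$, where it represents the divisor at infinity. It is positive definite on $\cE\setminus\{w=0\}$, and
\begin{equation}\label{eq:beta}
\beta\ge\frac{|w|^2}{1+|w|^2}\,\omega_M,\qquad
\beta\ge C^{-1}|w|^2\omega_\cE\quad\text{on }\{|w|\le1\},
\end{equation}
where $\omega_\cE$ is a fixed hermitian form on $\cE$. The first inequality holds because $\frac12\log(1+|w|^2)$ is a convex increasing function of $\log|w|$. For the other two assertions, note that $2\beta\ge(1+|w|^2)^{-2}dd^c|w|^2$. At the centre of a normal frame, $dd^c|w|^2$ is the euclidean form of the fibre plus $2d\,|w|^2\omega_M$.

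We take $\theta=\theta_M+m\beta$ and let $L$ be the corresponding line bundle. The integer $m\ge2$ is arbitrary, except in the proof of (iii) where it is taken large. The relation
$$
u=\f+\tfrac m2\log(1+|w|^2)
$$
identifies $\theta$-psh functions $\f$ on $X$ with $\theta_M$-psh functions $u$ on $X^0$ such that $u\le m\log^+|w|+O(1)$. The two functions agree on $\{w=0\}$.

The function $\log|w|-\frac12\log(1+|w|^2)$ extends to a $(\theta_M+\beta)$-psh function on $X$, locally bounded off $\{w=0\}$. Since $\beta\ge0$ and $\int_X\beta^n>0$, it follows that $L$ is big, and has non-negative degree on each curve not contained in $\{w=0\}$. The remaining curves are mapped into $Z$, where $\theta_M$ is nef. Hence $L$ is nef.

\subsection{Restriction of potentials}

We prove (i). Let $u$ correspond to $\f$ and set $\overline u(z)=\max_{\pi^{-1}(z)}u$ for $z\in Y$. In the Stein factorization $X^0\to Y'\to Y$, the first map has compact connected fibres, on which $u$ is constant. The second map is a finite surjection between normal varieties, hence is open and closed. It follows that $\overline u$ is upper semi-continuous, and is exponentially continuous if $u$ is.

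The function $\overline u$ is $\theta_M$-psh on a dense Zariski open set over which $\pi$ is an unramified covering of manifolds. At every point of $Y$ it is the upper limit of its values on that set, because $u$ has the same property upstairs. Since $Y$ is normal, $\overline u$ is $\theta_M$-psh on $Y$ (\cite[Th\'eor\`eme 1.7]{Dem}, \cite{FN}). In particular its restriction to a complex submanifold contained in $Y$ is $\theta_M$-psh or identically $-\infty$.

Restricting to $Z_v$, we see that $\widehat\f$ is psh or identically $-\infty$ on $E_v\setminus\{0\}$. Next fix a link and $\mu\ne0$, and restrict to the curve $\PP^1\times\{[\mu]\}\subset Z_{vv'}$. The function
$$
\overline u+\log\|y_v\,a\mu+y_{v'}\,b\mu\|-\log\|(y_v,y_{v'})\|
$$
is subharmonic or identically $-\infty$ on $\PP^1$, hence constant. Its values at $[1:0]$ and $[0:1]$ are $\widehat\f(a\mu)$ and $\widehat\f(b\mu)$.\qed

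\subsection{Extension of tame weights}

We prove (ii) by a gluing of Richberg type \cite{R}, in which the parameter $\ell$ plays the role of the cut-off function. Let $\Phi(\xi,\ell)$ be a tame family. We work on $\Omega=\{0<|w|<\e\}\subset X^0$ with $\e$ small, and represent $p(x)$ by unit vectors $(y,\xi)$. Put
$$
\Omega_v=\Omega\cap\{|y_v|>|w|^{16}\},\qquad\ell_v=\log|w|+\log|y_v|.
$$
The function $\ell_v$ is psh, since $dd^c\log|w|\ge\omega_M$. At each point some $|y_{v}|$ exceeds $c_0:=\frac12|V|^{-1/2}$, so the $\Omega_v$ cover $\Omega$.

By \eqref{eq:close}, there is a point of $Z$ with unit representatives $(y^*,\xi^*)$ within $C|w|^{290}$ of $(y,\xi)$. If $x\in\Omega_v$, then $y_v^*\ne0$, and \eqref{eq:onZ} gives
$$
\|\xi_v/y_v-\xi^*_v/y^*_v\|\le C|w|^{274}.
$$
In particular $\|\xi_v/y_v\|$ is bounded away from $0$ and $\infty$ on $\Omega_v$. For $\ell\ge17\log|w|$, the Lipschitz constant in (T2) is at most $C|w|^{-272}$. Applying (T3) at $(y^*,\xi^*)$ if $v\neq v'$, and monotonicity in $\ell$, we find that on $\Omega_v\cap\Omega_{v'}$
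\begin{equation}\label{eq:compare}
\Phi(\xi_v/y_v,\ell)\le\Phi(\xi_{v'}/y_{v'},\ell')+C|w|^2
\end{equation}
whenever $17\log|w|\le\ell\le16\ell'$ and $\ell'<\ell_0$.

By (T1) and log-homogeneity, the function
$$
u_v=\Phi(\xi_v/y_v,\ell_v)+e^{\ell_v}
$$
is well defined, bounded above and $\theta_M$-psh on $\Omega_v$. Set $u(x)=\max_{\Omega_v\ni x}u_v(x)$. Near a point of $\Omega\cap\partial\Omega_v$ we have $|y_v|<2|w|^{16}$, and $|y_{v'}|>c_0$ for some $v'$. If $\e$ is small, the nearby points of $\Omega_v$ satisfy
$$
17\log|w|\le\ell_v\le16\ell_{v'},\qquad e^{\ell_v}+C|w|^2\le c_0|w|\le e^{\ell_{v'}}.
$$
So $u_v\le u_{v'}$ there, by \eqref{eq:compare}. Hence $u$ is $\theta_M$-psh on $\Omega$. Being bounded above, it extends across $\{w=0\}$.

Let $x_0\in X_{v'}$. Near $x_0$ we have $u\ge\Phi(\xi_{v'}/y_{v'},-\infty)$ off $\{w=0\}$. The right-hand side is $\theta_M$-psh or identically $-\infty$, so the inequality persists at $x_0$. On the other hand, fix $\ell'<\ell_0$. By \eqref{eq:compare}, $u\le\Phi(\xi_{v'}/y_{v'},\ell')+O(|w|)$ on $\Omega$ near $x_0$. Taking the upper limit at $x_0$ and letting $\ell'\to-\infty$, we conclude that $u(x_0)=\Phi(\xi_{v'}/y_{v'},-\infty)$. This is the required value.

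Finally choose $C'$ with $m\log|w|+C'\ge u$ on $\{\e/2\le|w|<\e\}$. The function equal to $\max(u,m\log|w|+C')$ on $\{|w|<\e\}$, and to $m\log|w|+C'$ elsewhere, is $\theta_M$-psh on $X^0$. The associated $\f$ has all the properties stated in (ii).\qed

\subsection{Extension of smooth weights}

We prove (iii). Let $\rho$ be a smooth weight. The open sets $U_v=\{y_v\ne0,\ \xi_v\ne0\}\subset M$ cover $Z$. With unit representatives, $f_v=\rho(\xi_v/y_v)$ is a smooth $\theta_M$-psh function on $U_v$. Take smooth functions $\chi_v\ge0$, compactly supported in $U_v$, with $\sum\chi_v=1$ near $Z$, and set $f=\sum\chi_vf_v$.

Fix $z\in Z\cap U_{v'}$ and put $D_v=f_v-f_{v'}$. Near $z$,
$$
\theta_M+dd^cf\ge\sum_v\big(D_v\,dd^c\chi_v+dD_v\wedge d^c\chi_v+d\chi_v\wedge d^cD_v\big),
$$
and only the indices $v\ne v'$ with $z\in U_v$ contribute. For such $v$, the set $Z$ is smooth near $z$ and $D_v$ vanishes on it, by \eqref{eq:onZ}. Hence $D_v=\re\sum h_is_i$ near $z$, with $h_i$ smooth. By \eqref{eq:close}, the pull-back of $D_v$ to $X^0$ is also the pull-back of the function $\re\sum h_i\sigma_jw_{ij}^q$ on $\cE$. This function and its differential are $O(|w|^2)$.

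As $Z$ is compact, we get $\theta_M+dd^cf\ge-C|w|^2\omega_\cE$ in a neighbourhood of $\{w=0\}$ in $X$. Outside this neighbourhood we use $\theta_M+dd^cf\ge-C\omega_M$. By \eqref{eq:beta}, $\theta_M+m\beta+dd^cf\ge0$ on $X$ for $m$ large. This completes the proof of Theorem \ref{thm:real}.\qed

\section{The case of semi-positive classes}\label{sec:semipositive}

\subsection{A family of wells}

Let $\chi(r)=\log r-r+1$ for $0\le r\le1$, and $\chi(r)=0$ for $r\ge1$. For $i\ge1$, $k\in\Z$ and $(t,c)\in\C^*\times\C$ we put
$$
\sigma=\frac1t-2^i,\qquad z=\frac{c-1}t+k,\qquad r_{i,k}=|2\sigma|^{32}+|4z|^2,
$$
and for $\ell<0$
$$
W_{i,k}(t,c,\ell)=16^{-i}\max\{\chi(r_{i,k}),\ell\},\qquad W_{i,k}(0,c,\ell)=0.
$$
This function is supported in the compact set $S_{i,k}=\{r_{i,k}\le1\}$, and takes the value $16^{-i}\ell$ at $(2^{-i},1-k2^{-i})$. On $S_{i,k}$ we have $|\sigma|\le\frac12$, $|z|\le\frac14$ and $\frac45\le2^i|t|\le\frac43$. The sets $S_{i,k}$ are pairwise disjoint, and form a locally finite family in $\{t\ne0\}$. Note that
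\begin{equation}\label{eq:shift}
W_{i,k}(t,c-t,\ell)=W_{i,k-1}(t,c,\ell).
\end{equation}
For a set $I$ of pairs $(i,k)$ we write $W_I=\sum_IW_{i,k}=\inf_IW_{i,k}$, so that $\ell\le W_I\le0$.

\begin{lem}\label{lem:wells}
The following hold on $\{|c|<16\}$.
\begin{enumerate}[\rm(a)]
\item $W_I(\cdot,\ell)$ is $Ce^{-\ell}$-Lipschitz.
\item Let $B$ be a smooth psh function whose Levi form, on a tangent vector $(\dot t,\dot c)$, is at least $\delta(|\dot t|^2+|t\dot c|^2)$ where $|t|<1$, for some $\delta>0$. If $\e>0$ is small, then $B+\e W_I(\cdot,\re\tau)$ is psh in $(t,c,\tau)$, $\re\tau<0$.
\item If $I$ contains all pairs $(i,0)$, then $W_I(t,1,16\ell)\le W_I(2t,0,\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dot\sigma=-\dot t/t^2$ and $\dot z=\dot c/t-(c-1)\dot t/t^2$. Hence, near $S_{i,k}$,
\begin{equation}\label{eq:deriv}
|\dot\sigma|^2+|\dot z|^2\le C\,16^i\big(|\dot t|^2+|t\dot c|^2\big).
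\end{equation}
Where $\chi(r)\ge\ell$ we have $0\le\chi'(r)\le e^{1-\ell}$. So all the $W_{i,k}$ are $Ce^{-\ell}$-Lipschitz with the same $C$, which gives (a).

The function $\chi(r)+r$ is convex and increasing in $\log r$, and $\log r_{i,k}$ is psh. Thus $dd^c\chi(r_{i,k})\ge-dd^cr_{i,k}$. By \eqref{eq:deriv}, $B+\e16^{-i}\chi(r_{i,k})$ is psh near $S_{i,k}$, for $\e$ small independently of $i$ and $k$. The function in (b) is there the maximum of this function and $B+\e16^{-i}\re\tau$. It is therefore psh off $\{t=0\}$. Being continuous, it is psh across $\{t=0\}$ as well.

For (c) we may assume that $(2t,0)\in S_{i,k}$, since otherwise the right-hand side vanishes. At this point $\sigma=1/(2t)-2^i$ and $z=k-2^i-\sigma$, which forces $k=2^i$ and $z=-\sigma$. Hence
$$
W_I(2t,0,\ell)\ge16^{-i}\max\{\chi(|4\sigma|^2),\ell\}.
$$
Since $1/t-2^{i+1}=2\sigma$, we also have
$$
W_I(t,1,16\ell)\le W_{i+1,0}(t,1,16\ell)=16^{-i}\max\{\tfrac1{16}\chi(|4\sigma|^{32}),\ell\}.
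$$
Finally $\chi(r^{16})\le16\chi(r)$, because $s\mapsto\chi(e^s)$ is concave and vanishes at $0$.
\end{proof}

Inequality (c) is the reason for the two exponents in $r_{i,k}$. Each well is sixteen times steeper along the lines $z={\rm const}$ than across them, and this allows the coefficients $16^{-i}$ to decay.

\smallskip

We apply the lemma to $B(t,c)=(\im c\bar t)^2+2560|t|^2$. The Levi form of the first term is
$$
\tfrac12|\bar t\dot c-\bar c\dot t|^2+2\im(c\bar t)\im(\dot c\,\overline{\dot t})
\ge\tfrac12|t\dot c|^2-3|c|\,|t\dot c|\,|\dot t|
\ge\tfrac14|t\dot c|^2-9|c|^2|\dot t|^2,
$$
so $B$ satisfies the hypothesis of (b). Moreover $B(t,c-t)=B(t,c)$ and $B(t,1)\le B(2t,0)$. Let $I$ be the set of all pairs, fix $\e$ as in (b), and set $\phi=B+\e W_I$. By \eqref{eq:shift} and (c),
\begin{equation}\label{eq:phi}
\phi(t,c-t,\ell)=\phi(t,c,\ell),\qquad\phi(t,1,16\ell)\le\phi(2t,0,\ell).
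\end{equation}

\subsection{The diagram}

Let $E_1=E_2=\C\oplus\C^3$. We identify $x\in\C^3$ with $(1,x)$, and a log-homogeneous function with its restriction to $\C^3$. An injective affine map into $\C^3$ is identified with its homogenization. The diagram $\cD$ has the following five links, where the subscripts indicate the space and $\lambda$ is as in Remark \ref{rem:rotation}:
\begin{align}
(t,c,\zeta)_1&\sim(t,c,\lambda\zeta)_1,\tag{L1}\\
(t,\eta,\zeta)_2&\sim(t,\lambda\eta,\lambda\zeta)_2,\tag{L2}\\
(t,c,c-t)_1&\sim(t,c-t,c-t)_1,\tag{L3}\\
(2t,0,0)_1&\sim(t,2t,1)_2,\tag{L4}\\
(t,0,0)_2&\sim(t,1,1)_1.\tag{L5}
\end{align}
Set $x_i=(2^{-i},1,1)_1$ for $i\ge1$, and $x_\infty=(0,1,1)_1$.

\begin{lem}\label{lem:chain}
Every weight $G$ on $\cD$ satisfies $G(x_{i+1})\le G(x_i)$. If $G$ is exponentially continuous, then $G(x_\infty)\le G(x_1)$.
\end{lem}

\begin{proof}
Write $G_1,G_2$ for the restrictions of $G$ to the two spaces, and let $t=2^{-i}$. For real $c\ge t$, Remark \ref{rem:rotation} with (L1), and then (L3), give
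$$
G_1(t,c,c)\ge G_1(t,c,c-t)=G_1(t,c-t,c-t).
$$
Applying this $2^i$ times, and then (L4), (L2) and (L5), we obtain
$$
G(x_i)\ge G_1(t,0,0)=G_2(t/2,t,1)\ge G_2(t/2,0,0)=G(x_{i+1}).
$$
The second assertion follows since $x_i\to x_\infty$.
\end{proof}

\begin{lem}\label{lem:smooth}
The diagram $\cD$ has a smooth weight $\rho$.
\end{lem}

\begin{proof}
Let $\kappa$ be a smooth even probability density supported in $[-\frac13,\frac13]$, and consider the regularized maximum
$$
\cM(s_0,\dots,s_3)=\int\max_j(s_j+h_j)\prod_j\kappa(h_j)\,dh_j.
$$
It is smooth, symmetric, convex, non-decreasing and at least $\max s_j$, and it commutes with the addition of a constant to all the entries. Since $\frac23<\log2$, an entry which is at least $\log2$ below the largest one can be replaced by $-\infty$ without changing $\cM$. We say that such an entry is negligible. The functions
\begin{align*}
\rho_1(t,c,\zeta)&=\cM\big(0,\log|t/2|,\log|c/8|,\log|\zeta/2|\big),\\
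\rho_2(t,\eta,\zeta)&=\cM\big(0,\log|t/2|,\log|\eta/2|,\log|\zeta/2|\big)
\end{align*}
homogenize to smooth psh functions on $E_v\setminus\{0\}$, and they respect (L1) and (L2). On both sides of (L3) the third entry is negligible, because $|c|\le2\max(|t|,|c-t|)$, and the other entries agree. Both sides of (L4) give $\cM(0,\log|t|,-\infty,-\infty)$. Both sides of (L5) give $\cM(0,\log|t/2|,-\infty,-\infty)$.
\end{proof}

\begin{lem}\label{lem:tame}
There is a tame family $\Phi$ on $\cD$ with $\Phi-\rho$ uniformly bounded, such that $\Phi(x_1,\ell)=-\frac12$ and $\Phi(x_\infty,\ell)=0$ for all $\ell<\ell_0$.
\end{lem}

\begin{proof}
The open sets $O_v=\{\rho_v<\log2\}\subset\C^3$ are bounded, and $|c|<16$ on $O_1$. Define on $O_1$ and $O_2$ respectively
\begin{align*}
f_1(t,c,\zeta,\ell)&=\phi(t,c,\ell),\\
f_2(t,\eta,\zeta,\ell)&=\max\{\phi(t,1,\ell),\ \phi(2t,0,\ell)+\log|\zeta|\}.
\end{align*}
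Choose $\delta>0$ such that $\delta f_v\le\frac1{10}$ for all $\ell<0$, and set
$$
\Phi=\max\{\delta f_v,\rho_v-\tfrac12\}\ \text{ on }O_v,\qquad
\Phi=\rho_v-\tfrac12\ \text{ elsewhere}.
$$
The two formulas agree where $\frac35\le\rho_v<\log2$, so (T1) holds. The function $\Phi-\rho_v$ is uniformly bounded, and is constant outside a fixed compact subset of $O_v$. The term involving $\log|\zeta|$ can realize the maximum only where $|\zeta|$ exceeds a fixed positive constant. Thus (T2) follows from Lemma \ref{lem:wells}(a).

As $\rho$ is a weight, it is enough to check (T3) for $f_1,f_2$ on $O_1,O_2$. They take equal values on both sides of (L1), (L2), (L5), and of (L3) by \eqref{eq:phi}. For (L4), the inequality in \eqref{eq:phi} gives
$$
f_2(t,2t,1,16\ell)\le\phi(2t,0,\ell)=f_1(2t,0,0,\ell)\le f_2(t,2t,1,\ell),
$$
which implies (T3) in both directions.

Lastly $\rho(x_1)=\rho(x_\infty)=0$ and $\phi(0,1,\ell)=0$, whereas $\phi(\frac12,1,\ell)\to-\infty$ as $\ell\to-\infty$. It remains to take $\ell_0$ negative enough.
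\end{proof}

\subsection{Proof of (A)}

Apply Theorem \ref{thm:real} to $\cD$, with any $n\ge5$. By Lemma \ref{lem:smooth} the class $\a=c_1(L)$ is semi-positive. By Lemma \ref{lem:tame} there is a bounded $\f\in PSH(X,\theta)$ such that
\begin{equation}\label{eq:gap}
\widehat\f(x_1)<\widehat\f(x_\infty).
\end{equation}
By Lemma \ref{lem:chain}, no continuous $\theta$-psh function satisfies \eqref{eq:gap}. But if $\theta$-psh functions $\f_j$ decrease to $\f$, then their maxima on a compact set decrease to that of $\f$. So $\f_j$ satisfies \eqref{eq:gap} for large $j$, and is discontinuous. Passing from $\theta$ to a semi-positive representative only adds a fixed smooth function to all potentials.\qed

\subsection{Discontinuous Monge-Amp\`ere potentials}

We prove the Corollary, keeping the same $X$, $\theta$ and $\f$; here again the choice of the representative $\theta$ is irrelevant. Fix a K\"ahler form $\omega$. We use two known facts about semi-positive and big classes.

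-- If $h$ is smooth, then $(\theta+dd^cP_\theta(h))^n\le{\bf 1}_{\{P_\theta(h)=h\}}(\theta+dd^ch)^n$ \cite{Ber,DNT}.

-- If $0\le f\in L^2$ and $\int f\omega^n=\int\theta^n$, then $(\theta+dd^c\f_f)^n=f\omega^n$ has a unique bounded $\theta$-psh solution with $\sup\f_f=0$ \cite{EGZ09}. Moreover $\f_{f_k}\to\f_f$ uniformly when such densities $f_k$ converge to $f$ in $L^2$ \cite{GZ}.

Take smooth functions $h_j$ decreasing to $\f$. Then $P_\theta(h_j)$ decreases to $\f$, so $u=P_\theta(h_j)$ satisfies \eqref{eq:gap} for some $j$. The function $u$ is bounded, and its Monge-Amp\`ere measure has a bounded density $f$. Approximate $f$ in $L^2$ by smooth positive densities $f_k$ of the same mass. Then $\f_{f_k}\to u-\sup u$ uniformly. For large $k$, the function $\f_{f_k}$ therefore satisfies \eqref{eq:gap} and is discontinuous.\qed

\subsection{Proof of (B)}

Add to $\cD$ the link, defined on $F=\C$, which sends $1$ to the vectors
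$$
e^{1/2}(1,x_1)\sim(1,x_\infty)
$$
of $E_1$. The family of Lemma \ref{lem:tame} vanishes at both vectors, so it is tame on the enlarged diagram. Theorem \ref{thm:real} thus yields, for each $n\ge5$, a nef and big class with a bounded potential. A continuous potential would give a finite continuous weight $G$ with $G(x_1)=G(x_\infty)-\frac12$, contradicting Lemma \ref{lem:chain}.\qed

\section{Polar vs non-bounded locus}\label{sec:polar}

\subsection{Wells of infinite depth}

We now keep only the wells met on the way from $c=1$ to $c=0$, and we no longer truncate them. Let
$$
I=\{(i,k)\,|\,0\le k\le2^i\},\qquad I'=\{(i,k)\,|\,0\le k<2^i\}.
$$
The functions $W_I$ and $W_{I'}$ are supported in $\{|t|\le1,\ |c|\le3\}$. We extend them by zero to $\PP^2$, with homogeneous coordinates $\gamma=(\gamma_0,\gamma_1,\gamma_2)$ and $(t,c)=(\gamma_1/\gamma_0,\gamma_2/\gamma_0)$. Set
$$
\Phi(\gamma,\ell)=\log\|\gamma\|+\e W_I,\qquad
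\Psi(\gamma,\ell)=\tfrac12\log\|\gamma\|+\e W_{I'}.
$$
By Lemma \ref{lem:wells}(b), we can fix $\e\in(0,\frac14]$ so that both functions satisfy (T1). Consider the linear maps
$$
g\gamma=(\gamma_0,\gamma_1,\gamma_2-\gamma_1),\qquad
a\mu=\tfrac12(\mu_0,\mu_1,\mu_0),\qquad b\mu=(\mu_0,2\mu_1,0),
$$
where $\mu\in\C^2$. Both $g$ and $g^{-1}$ have norm at most $2$.

\begin{lem}\label{lem:ineq}
For all $\ell<0$,
\begin{gather}
\Psi(\gamma,\ell)+\tfrac12\log|\gamma_2|\le\Phi(\gamma,\ell),\label{eq:I1}\\
\max\{\Phi(\gamma,\ell),\Phi(g\gamma,\ell)\}\le\Psi(\gamma,\ell)+\tfrac12\log\max_j|8\gamma_j|,\label{eq:I2}\\
\Phi(a\mu,16\ell)\le\Phi(b\mu,\ell).\label{eq:I3}
\end{gather}
\end{lem}

\begin{proof}
Outside the sets $S_{i,2^i}$ we have $W_I=W_{I'}$, and \eqref{eq:I1} is clear. On $S_{i,2^i}$ we have $W_{I'}=0$ and $c=t(z+\sigma)$, so $|c|\le r^{1/32}\le1$, where $r=r_{i,2^i}$. Since $\chi(r)\ge\log r$, it follows that
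$$
\e W_I\ge2\e\log|c|\ge\tfrac12\log(|\gamma_2|/\|\gamma\|),
$$
which is \eqref{eq:I1}. Next $W_I\le W_{I'}$, and $W_I\circ g\le W_{I'}$ by \eqref{eq:shift}. Together with $4\|\gamma\|\le\max|8\gamma_j|$, this gives \eqref{eq:I2}. Inequality \eqref{eq:I3} follows from Lemma \ref{lem:wells}(c) and $\|a\mu\|\le\|b\mu\|$.
\end{proof}

\subsection{Propagation of poles}

Put $\xi_i=(1,2^{-i},1)$ and $\xi_\infty=(1,0,1)$. The diagram $\cD'$ consists of the space $E=\C^3$, of six spaces $E_j^\pm=\C^3\oplus\C$ $(j=0,1,2)$ whose points are written $(\gamma,\zeta)_j^\pm$, and of $J=\C^2\oplus\C^2$. Vectors without a subscript indicating the space belong to $E$. The links are
\begin{gather}
(\gamma,\zeta)_j^\pm\sim(\gamma,\lambda\zeta)_j^\pm,\qquad(\mu,\mu')_J\sim(\mu,\lambda\mu')_J,\tag{M1}\\
\gamma\sim(\gamma,\gamma_2)_0^+,\qquad g\gamma\sim(\gamma,0)_0^-,\tag{M2}\\
(\gamma,8\gamma_j)_j^+\sim(\gamma,\gamma_2)_{j+1}^+,\qquad
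(\gamma,8\gamma_j)_j^-\sim(\gamma,0)_{j+1}^-\qquad(j=0,1),\tag{M3}\\
(\gamma,8\gamma_2)_2^+\sim(\gamma,8\gamma_2)_2^-,\tag{M4}\\
b\mu\sim(\mu,\mu)_J,\qquad a\mu\sim(\mu,0)_J,\tag{M5}\\
\nu\xi_1\sim2\nu\xi_1\qquad(\nu\in\C).\tag{M6}
\end{gather}

\begin{lem}\label{lem:poles}
Every weight on $\cD'$ equals $-\infty$ at $\xi_i$ for all $i\ge1$.
\end{lem}

\begin{proof}
Call a vector a pole if the weight is $-\infty$ there. By (M6) and log-homogeneity, $\xi_1$ is a pole.

Suppose that $\gamma\in E$ is a pole and $\gamma_2\ne0$. By Remark \ref{rem:rotation}, if $(\gamma,\gamma_2)_j^+$ is a pole, then so is $(\gamma,\zeta)_j^+$ for every $\zeta$. Following (M2), (M3) and (M4), we find that $(\gamma,8\gamma_2)_2^-$ is a pole. By the same remark, if $(\gamma,\zeta)_j^-$ is a pole, then so is $(\gamma,0)_j^-$. Following (M3) and (M2) backwards, we find that $g\gamma$ is a pole.

Thus if $\xi_i$ is a pole, so is $g^{2^i}\xi_i=(1,2^{-i},0)=b\mu$, where $\mu=(1,2^{-i-1})$. By (M5) and Remark \ref{rem:rotation}, so is $a\mu=\frac12\xi_{i+1}$.
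\end{proof}

\begin{lem}\label{lem:tame2}
The family $\Phi$ on $E$ extends to a tame family on $\cD'$.
\end{lem}

\begin{proof}
Write $\Phi^+=\Phi$, $\Phi^-(\gamma,\ell)=\Phi(g\gamma,\ell)$, and let $m_j(\gamma,\zeta)$ be the largest of the numbers $|\zeta|$ and $|8\gamma_k|$, $0\le k<j$. We use the functions
\begin{align*}
\max\big\{\Phi^\pm(\gamma,\ell),\ \Psi(\gamma,\ell)+\tfrac12\log m_j(\gamma,\zeta),\ \log|\zeta|+2\ell\big\}&\quad\text{on }E_j^\pm,\\
\max\{\Phi(a\mu,\ell),\Phi(b\mu',\ell)\}&\quad\text{on }J,
\end{align*}
with the convention that $\Phi$ and $\Psi$ equal $-\infty$ at the origin. They are log-homogeneous and satisfy (T1).

On the unit spheres they are at least $2\ell-C$. A term can therefore realize the maximum only where all the quantities whose logarithms occur in it are at least $C^{-1}e^{4\ell}$. By Lemma \ref{lem:wells}(a), its local Lipschitz constant there is $O(e^{-5\ell})$. This gives (T2).

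Let $\ell<-3$. The term $\log|\zeta|+2\ell$ can be discarded where $|\zeta|\le8\|\gamma\|$, since $\Phi^\pm\ge\log\|\gamma\|-\log2+\ell$. The functions then take equal values on both sides of the links (M1)--(M4): for (M2) and (M3) we use \eqref{eq:I1}, and for (M4) we use \eqref{eq:I2}. Condition (T3) for (M5) follows from \eqref{eq:I3}. Finally $\Phi(\xi_1,\ell)=\log\|\xi_1\|+\e\ell/16$. So (T3) for (M6) amounts to $\log2+\e\ell\le\e\ell/16$, which holds once $\ell_0$ is negative enough.
\end{proof}

\subsection{Conclusion}

All the spaces of $\cD'$ have dimension at most four, so Theorem \ref{thm:real} applies for each $n\ge5$. Let $\a=c_1(L)$. Lemma \ref{lem:poles}, applied to $\widehat{V_\theta}$, shows that the non-empty fibres $\pi^{-1}[\xi_i]$ lie in $P(\a)$. By compactness they accumulate at a point $x\in\pi^{-1}[\xi_\infty]$. Since $W_I=0$ on $\{t=0\}$, Lemma \ref{lem:tame2} and Theorem \ref{thm:real}(ii) provide a $\theta$-psh function which vanishes at $x$. Hence $x\in\overline{P(\a)}\setminus P(\a)$. This proves (C). With Theorem \ref{thm:surfaces} and section \ref{sec:semipositive}, the proof of the main theorem is complete.\qed

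\smallskip

The dimensions three and four are not covered by these results. We do not know whether every semi-positive and big class on a compact K\"ahler threefold or fourfold has the approximation property.

\end{document}
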